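# Multiplicities in GGGRs, Restrictions and Tensor Products: Purity and Positivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf G$ be a connected reductive group over $\overline{\mathbb F}_p$, with $p$ large, and let $F$ be a Frobenius endomorphism. We study the multiplicity of the characteristic function of a character sheaf in a family of induced characters. The family accounts for generalised Gelfand–Graev representations, restrictions to reductive subgroups and tensor products. We prove that the multiplicity is always the trace of Frobenius on a pure, finite dimensional graded vector space. For restrictions and tensor products it follows that, over sufficiently divisible extensions of $\mathbb F_q$ and up to an explicit sign, the multiplicity is a polynomial with non-negative integer coefficients. This extends to all types and all character sheaves a theorem of Letellier on unipotent characters of $\mathrm{GL}_n$. We also obtain an analogue of Kac's positivity conjecture for the number of orbits of any connected reductive group on any rational module.

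**Contents.** 1. Introduction. 2. Conventions. 3. Character Sheaves and Their Local Models. 4. Layers. 5. Passing to the Lie Algebra. 6. The Multiplicity Varieties. 7. Proof of the Main Theorem. 8. Orbits, Almost Characters and Special Characters.

## 1. Introduction

**1.1.** Let $\mathbf G$ be a connected reductive algebraic group over $\mathbb K=\overline{\mathbb F}_p$, with Lie algebra $\mathfrak g$ and a Frobenius endomorphism $F$ defining an $\mathbb F_q$-structure. We write $G=\mathbf G^F$, and likewise for other groups.

In [Ta13] Taylor sets out to compute the multiplicities of irreducible characters in Kawanaka's generalised Gelfand–Graev representations (GGGRs) [Kaw85]. His plan has two steps. One first finds the multiplicities of the characteristic functions $\chi_A$ of character sheaves. One then converts to irreducible characters using Lusztig's Fourier matrices and certain scalars, some of which Taylor determines in classical types.

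For GGGRs the first step is due to Lusztig [Lu92], who showed that the answer is governed by local intersection cohomology Betti numbers. This positivity belongs to the basis $\{\chi_A\}$ and not to the irreducible characters. For instance, the cuspidal unipotent character of $\mathrm{Sp}_4(q)$ occurs $\frac12q(q-1)^2$ times in the regular representation.

The same first step is needed to decompose restrictions to reductive subgroups and tensor products. Here there is no evident reason for positivity, because a restriction or tensor product of character sheaves is usually not a sum of shifted character sheaves. We show that these multiplicities are nevertheless given by Betti numbers.

**1.2.** We treat all three problems at once. Let $e,e_-\in\mathfrak g^F$ be the nilpotent members of an $\mathfrak{sl}_2$-triple, where $e=e_-=0$ is allowed. Let $\gamma$ be the associated cocharacter and $\mathfrak g=\bigoplus\mathfrak g(i)$ its grading, with $e\in\mathfrak g(2)$. Let $\varphi\in\mathfrak g^*$ correspond to $e_-$ under a non-degenerate invariant form defined over $\mathbb F_q$. Choose an $F$-stable Lagrangian $\mathfrak l\subseteq\mathfrak g(1)$ for the form $\varphi([-,-])$, and put
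$$\mathfrak u=\mathfrak l\oplus\bigoplus_{i\geqslant2}\mathfrak g(i),\qquad \mathbf U=\exp\mathfrak u .$$

Let $\mathbf H\leqslant\mathbf G$ be an $F$-stable connected reductive subgroup which centralises $e$, $e_-$ and $\gamma$ and stabilises $\mathfrak l$. Let $V$ be a finite dimensional rational $\mathbf H$-module defined over $\mathbb F_q$. Fix a non-trivial additive character $\psi$ of $\mathbb F_q$. We denote by $\Gamma$ the character of $G$ induced from the character
$$h\exp(z)\longmapsto|\{v\in V^F\mid hv=v\}|\cdot\psi(\varphi(z))$$
of $HU$. The main cases, with $V=0$, are as follows.

- If $\mathbf H=1$ then $\Gamma$ is a GGGR.
- If $e=0$ then $\langle\chi,\Gamma\rangle=\langle\chi|_H,1\rangle_H$.
- If $e=0$ and $\mathbf H$ is diagonal in $\mathbf G=\mathbf H^r$ then we obtain the multiplicities in tensor products.

Replacing $\mathbf G$ by $\mathbf G\times\mathbf H$ lets us pair with any characteristic function of $\mathbf H$ in place of $1$. For $e\ne0$ this describes the multiplicity spaces of a GGGR as $H$-modules.

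**1.3.** We say that $(\star)$ holds if $p$ exceeds a bound, specified in 2.3, which depends only on the root data of $\mathbf G$ and $\mathbf H$ and the weights of $\mathbf H$ on $\mathfrak g\oplus V$.

Let $A$ be an $F$-stable character sheaf of $\mathbf G$ whose support has codimension $c$. We let $\chi_A$ be the trace function of $A[-\dim\mathbf G]$, with a Weil structure of weight $0$ as in 3.1. This is $(-1)^{\dim\mathbf G}$ times Lusztig's characteristic function of norm $1$. We write $\langle\chi_A,\Gamma\rangle_m$ for the multiplicity obtained when $F$ is replaced by $F^m$ and $\psi$ by its composite with the trace.

**Theorem 1.4.** *Assume $(\star)$. There is a finite dimensional graded $\overline{\mathbb Q}_\ell$-vector space $\mathcal M=\bigoplus_{i\geqslant0}\mathcal M^i$, with an action of $F$, having the following properties.*

*(a) Each $\mathcal M^i$ is pure of weight $i$, and for all $m\geqslant1$*
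$$\langle\chi_A,\Gamma\rangle_m=\sum_i(-1)^i\operatorname{Tr}(F^m,\mathcal M^i).$$

*(b) Suppose $e=0$. Then $\mathcal M^i=0$ unless $i\equiv c\pmod 2$, and each eigenvalue of $F$ on $\mathcal M^i$ is $q^{i/2}$ times a root of unity. Hence for all sufficiently divisible $m$*
$$(-1)^c\langle\chi_A,\Gamma\rangle_m=\sum_i\dim(\mathcal M^i)\,q^{mi/2}.$$

The space $\mathcal M$ is constructed explicitly in (7.1).

**Corollary 1.5.** *Let $A_1,\dots,A_r$ be $F$-stable character sheaves of $\mathbf G$, and let $c$ be the sum of the codimensions of their supports. Assume $(\star)$ for the diagonal $\mathbf G\leqslant\mathbf G^r$. Then there is a polynomial $P$ with coefficients in $\mathbb N_0$ such that, for all sufficiently divisible $m$,*
$$(-1)^c\langle\chi_{A_1}\cdots\chi_{A_r},1\rangle_m=P(q^{m/2}).$$

The $\chi_A$ form an orthonormal basis of the class functions, and their conjugates come from the dual sheaves [Lu85, §25]. So the case $r=3$ says that *the functions $(-1)^c\chi_A$ multiply with non-negative polynomial structure constants.*

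**Corollary 1.6.** *Let $\mathbf H$ be a connected reductive group over $\mathbb F_q$, let $V$ be a rational $\mathbf H$-module over $\mathbb F_q$, and let $\mathbf P_1,\dots,\mathbf P_r$ be $F$-stable parabolic subgroups, with $r\geqslant 0$. Assume that $p$ is large in terms of the root datum and the weights of $V$. For all sufficiently divisible $m$, the number of $\mathbf H(\mathbb F_{q^m})$-orbits on the $\mathbb F_{q^m}$-points of $V\times\prod_j\mathbf H/\mathbf P_j$ is a polynomial in $q^m$ with coefficients in $\mathbb N_0$.*

Consequences for irreducible characters are given in Section 8.

**1.7.** The closest earlier results concern general linear groups. Hiss and Lübeck [HL04] studied tensor product multiplicities as polynomials in $q$. Hausel, Letellier and Rodriguez-Villegas [HLR11] related the generic ones to quiver varieties. Positivity was proved by Letellier [Le13] for unipotent characters and by Scognamiglio [Sc24] for split semisimple characters. For representations of quivers, Corollary 1.6 follows from Kac's conjecture [Kac83], proved in [CV04] for indivisible dimension vectors and in [HLR13] in general.

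For other groups, Reeder [Re07] found formulas and degree bounds for restrictions of Deligne–Lusztig characters. Li and Wang [LW26] determined the degrees and leading terms of GGGR multiplicities for symplectic and orthogonal groups. Jakob and Yun [JY24] expressed the number of absolutely indecomposable $\mathbf G$-bundles on a curve in terms of the cohomology of Higgs moduli. We know of no earlier positivity theorem for tensor products or restrictions of arbitrary character sheaves.

**1.8.** Several ideas in the proof are borrowed. Counting points on a generic moment fibre by Fourier transform, and proving purity by deforming it to a contracting variety, come from [CV04] and its appendix by Nakajima. Adding a generic regular orbit and taking the sign component for the Weyl group comes from [HLR13]. The use of Slodowy slices follows [Lu92]. The shape of (7.1) resembles the formulas of [Le13] and the cohomological integrality decompositions of [BDIKP25].

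Our contribution is to decompose an arbitrary multiplicity over the layers of a toric arrangement, and to give a pure model for an arbitrary character sheaf along each layer. The Möbius function of the arrangement arises once on the group and once on the Lie algebra. Matching these two occurrences removes all the signs.

We do not treat small $p$, and we do not know whether the eigenvalues are always as in (b) when $e\neq0$. Divisibility of $m$ is necessary (see 7.4).

## 2. Conventions

**2.1.** We use $\overline{\mathbb Q}_\ell$-sheaves and fix a square root of $q$. The complex $\operatorname{IC}(\overline Y,\mathscr G)$ is normalised so that its restriction to $Y$ is $\mathscr G$ in degree $0$. The trace function of a Weil complex $K$ is $\chi_K$. We put $\Lambda=\{q^j\zeta\mid j\in\mathbb Z,\ \zeta\text{ a root of unity}\}$.

For quotient stacks we use the six operations, the trace formula and the theory of weights [Be93, LO08, Su12]. We also use the contraction principle [Br03]: if $\mathbb G_m$ contracts an affine variety $X$ to a point $i:\{0\}\to X$ and $K$ is equivariant, then $R\Gamma_c(X,K)\cong i^!K$.

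For a vector space $E$ we use the *unshifted* Fourier transform from $E^*$ to $E$, whose effect on trace functions is
$$\phi\longmapsto\Bigl(y\mapsto\sum_x\phi(x)\psi(x(y))\Bigr).$$
It is an equivalence, it preserves purity and weights, and it becomes $t$-exact after a shift by $\dim E$ [La87]. The same holds with parameters.

**2.2.** We write $y=y_s+y_n$ for the Jordan decomposition in a Lie algebra. If $X$ is a subset of a torus in $\mathbf G$, or a semisimple element of $\mathfrak g$, then $\mathbf G_X$ is its connected centraliser and $\mathfrak g_X$ is the Lie algebra of $\mathbf G_X$. If $C$ is a coset of a subtorus in a maximal torus, we denote that subtorus by $\mathbf Z_C$ and its Lie algebra by $\mathfrak z_C$. Note that $C\subseteq Z(\mathbf G_C)$. The sign $\epsilon_{\mathbf J}$ is $(-1)$ to the power of the $\mathbb F_q$-rank of $\mathbf J$.

**2.3.** For a maximal torus $\mathbf T\leqslant\mathbf H$ let $\Psi$ be the set of its weights on $\mathfrak g\oplus V$. It contains the roots of $\mathbf H$. The bound in $(\star)$ is chosen so that the following hold.

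- $(\star_1)$ For $\mathbf G$, $\mathbf H$ and their connected reductive subgroups of maximal rank, there is a non-degenerate invariant form, and $\exp$ is a bijection from nilpotent to unipotent elements satisfying the Campbell–Hausdorff formula. Jacobson–Morozov theory and the results quoted in 2.4, 3.3 and 5.2 are valid for these groups.
- $(\star_2)$ For nilpotent $n\in\mathfrak h$, the element $\exp(n)$ is the same in $\mathbf H$ and $\mathbf G$, and it acts on $\mathfrak g\oplus V$ by the exponential series.
- $(\star_3)$ For every $\Psi'\subseteq\Psi$, the group $X(\mathbf T)/\mathbb Z\Psi'$ has no $p$-torsion.

> From now on we assume $(\star)$.

**2.4.** The form $\varphi$ vanishes on $\mathfrak h$ and on $[\mathfrak h+\mathfrak u,\mathfrak u]$. Let
$$\mathcal S=\varphi+[e,\mathfrak g]^\perp\subseteq\mathfrak g^*$$
be the Slodowy slice. It is $\mathbf H$-stable and has codimension $2\dim\mathbf U$. The action map
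$$\mathbf U\times\mathcal S\longrightarrow\varphi+\mathfrak u^\perp\tag{2.1}$$
is an isomorphism [GG02, Lemma 2.1]. On $\varphi+\mathfrak u^\perp$ the restriction map $x\mapsto x|_{\mathfrak h}$ is $\mathbf U$-invariant. The action $t\cdot x=t^2\gamma(t)x$ commutes with $\mathbf H$, contracts $\mathcal S$ to $\varphi$, and multiplies $x|_{\mathfrak h}$ by $t^2$.

All this applies equally to $\mathbf G_C$, $\mathbf H_C$ and $\mathfrak u_C=\mathfrak u\cap\mathfrak g_C$ when $C$ lies in a torus of $\mathbf H$. We put $\mathbf U_C=\exp\mathfrak u_C$.

## 3. Character Sheaves and Their Local Models

**3.1.** We recall the structure of $A$ from [Lu84a] and [Lu85, §§3, 4, 7, 10]. There are a Levi subgroup $\mathbf L$, the preimage $\Sigma\subseteq\mathbf L$ of an isolated class of $\mathbf L/Z(\mathbf L)^\circ$, and a cuspidal local system $\mathscr E$ on $\Sigma$, with the following properties.

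Let $\mathbf N$ be the stabiliser of $(\mathbf L,\Sigma)$ in $\mathbf G$, and consider the finite Galois covering
$$\pi:\mathbf G\times^{\mathbf L}\Sigma\longrightarrow\widehat Y:=\mathbf G\times^{\mathbf N}\Sigma .$$
The open subset of $\widehat Y$ given by those $g\in\Sigma$ with $\mathbf G_{g_s}\leqslant\mathbf L$ maps isomorphically onto a subvariety $Y\subseteq\mathbf G$. We have $A=\operatorname{IC}(\overline Y,\mathscr G)[\dim Y]$, where $\mathscr G$ is a summand of the direct image under $\pi$ of the local system defined by $\mathscr E$. In particular $\mathscr G$ is a $\mathbf G$-equivariant local system on the whole of $\widehat Y$.

It has finite monodromy, and we give it a Weil structure whose eigenvalues are roots of unity. Then $\chi_A$ is the trace function of the complex $\operatorname{IC}(\overline Y,\mathscr G)[-c](-c/2)$, which is pure of weight $0$.

Let $\mathcal D$ be the set of $\mathbf G$-conjugates of the cosets $g_sZ(\mathbf L)^\circ$ with $g\in\Sigma$. This is a single $\mathbf G$-orbit, and each $D\in\mathcal D$ is a connected component of $Z(\mathbf G_D)$. A point of $\widehat Y$ can be written uniquely as a triple $(D,s,n)$, where $s\in D$ and $s\exp n$ is the Jordan decomposition of its image in $\mathbf G$.

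The fibre of $\widehat Y$ over $D$ is $D\times\mathcal O_D$, where $\mathcal O_D$ is a union of nilpotent orbits of $\mathfrak g_D$ of equal dimension. On this fibre $\mathscr G$ is a sum of external products of Kummer local systems on $D$ with cuspidal local systems. Moreover
$$c=\dim\mathbf G_D-\dim D-\dim\mathcal O_D.\tag{3.1}$$

**3.2.** Let $C$ be a coset of a subtorus in a maximal torus of $\mathbf G$. If $D\in\mathcal D$ contains $C$, then $\mathbf G_D$ is a Levi subgroup of $\mathbf G_C$ with connected centre $\mathbf Z_D$. Such $D$ form finitely many $\mathbf G_C$-orbits.

Let $Y_C$ be the set of $y\in\mathfrak g_C$ for which there is $D\in\mathcal D$ with
$$D\supseteq C,\qquad y_s\in\mathfrak z_D,\qquad(\mathbf G_C)_{y_s}=\mathbf G_D,\qquad y_n\in\mathcal O_D .$$
Here $D=C\,Z(\mathbf G_D)^\circ$ is determined by $y$. By (3.1), $Y_C$ is a finite union of Jordan classes of codimension $c$. Let $\mathscr G_C$ be the inverse image of $\mathscr G$ under the map $C\times Y_C\to\widehat Y$ given by $(s,y)\mapsto(D,s,y_n)$. We define the *local model* of $A$ along $C$ to be
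$$\mathscr B_C=\operatorname{IC}(C\times\overline{Y_C},\mathscr G_C)[-c](-c/2),$$
a complex on $C\times\mathfrak g_C$. If $C$ is $F$-stable we denote its trace function by $b_C$.

The complex $\mathscr B_C$ is pure of weight $0$. Geometrically it is a sum of complexes $\mathscr L\boxtimes B[-\dim\mathfrak g_C]$. Here $\mathscr L$ is a Kummer local system on $C$, and $B$ is a simple summand of a perverse sheaf induced from a cuspidal one which is constant along the centre of its Levi subalgebra. The construction is compatible with $F$ and with conjugation in $\mathbf G$.

Suppose that $D$ is $F$-stable, that $s\in D^F$, and that $\mathbf J$ is an $F$-stable connected reductive group having $\mathbf G_D$ as a Levi subgroup. We write $Q^{\mathbf J}_{D,s}$ for the generalised Green function of $\mathbf J$ attached to $\mathbf G_D$ and $\mathscr G|_{\{s\}\times\mathcal O_D}$ [Lu85, §8]. We define it using unshifted complexes and regard it as a function of nilpotent elements.

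**Proposition 3.3** (Lusztig, Letellier).

*(a) For semisimple $s\in G$ and nilpotent $n\in\mathfrak g_s^F$,*
$$\chi_A(s\exp n)=(-q^{1/2})^c\sum_{D\in\mathcal D^F,\ s\in D}\frac{|G_D|}{|G_s|}\,Q^{\mathbf G_s}_{D,s}(n).$$

*(b) Let $C$ be $F$-stable, $s\in C^F$ and $y\in\mathfrak g_C^F$. Put $\mathbf J=(\mathbf G_C)_{y_s}$. Then*
$$b_C(s,y)=(-q^{1/2})^c\sum_{D\in\mathcal D^F,\ D\supseteq C,\ y_s\in\mathfrak z_D}\frac{|G_D|}{|J|}\,Q^{\mathbf J}_{D,s}(y_n).$$

*(c) The Fourier transform of each $B$ in 3.2 is supported on the nilpotent cone of $\mathfrak g_C^*$.*

*(d) If $C$, $s$ and the nilpotent element $n$ are fixed by $F^m$, then the eigenvalues of $F^m$ on the stalks of $\mathscr B_C$ at $(s,n)$ are $m$th powers of elements of $q^{c/2}\Lambda$.*

*Proof.* Suppose first that $\mathscr G$ is replaced by the full direct image attached to an $F$-stable triple $(\mathbf L,\Sigma,\mathscr E)$. Then (a) is the character formula [Lu85, Theorem 8.5], with its terms grouped according to $D$.

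By [Lu85, §§10.4–10.6], the trace function of a summand is a linear combination of those attached to the rational forms of the triple. The coefficients depend only on the action of the endomorphism algebra of the direct image. So the same combination gives the trace function of $\mathscr G$ on $\widehat Y$, and (a) follows.

Part (b) follows in the same way from the character formula for Lie algebras, which involves the same generalised Green functions [Le05, §5.5]. Part (c) is proved in [Lu87]; see also [Le05, Chapters 5–6]. For (d), the restriction of $B$ to the nilpotent cone is given by the generalised Springer correspondence, and the eigenvalues are determined in [Lu85, §§24.2–24.8]. ∎

**3.4.** Write $\mathscr B_C$ as the Fourier transform of a complex on $C\times\mathfrak g_C^*$. By 3.3(c), that complex is geometrically a sum of terms $\mathscr L\boxtimes P$, with $P$ a simple equivariant perverse sheaf on the nilpotent cone $\mathcal N_C\subseteq\mathfrak g_C^*$.

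The terms with $\mathscr L$ trivial form a canonical summand. It is the inverse image of a semisimple $\mathbf G_C$-equivariant perverse sheaf $\mathscr P_C$ on $\mathcal N_C$, which is pure of weight $0$. A non-trivial Kummer local system on $C$ has no cohomology. Hence, for $F$-stable $C$,
$$\sum_{s\in C^F}b_C(s,y)=|Z_C|\sum_{x\in\mathcal N_C^F}\chi_{\mathscr P_C}(x)\,\psi(x(y)).\tag{3.2}$$

## 4. Layers

**4.1.** A *layer* of a maximal torus $\mathbf T\leqslant\mathbf H$ is a connected component of $\bigcap_{\alpha\in\Psi'}\ker\alpha$ for some $\Psi'\subseteq\Psi$. The torus $\mathbf T$ is itself a layer. A *layer* of $\mathbf H$ is a layer of one of its maximal tori.

For a layer $C$ let $V_C$ be the fixed space of $C$ in $V$. Then $C$ is a component of the group of those $z\in Z(\mathbf H_C)$ which act trivially on $\mathfrak g_C\oplus V_C$. So $C$ is a layer of every maximal torus of $\mathbf H$ containing it. By $(\star_3)$, $\mathfrak z_C$ is the intersection of the spaces $\ker d\alpha$ over those $\alpha\in\Psi$ which are trivial on $C$.

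Let $s\in\mathbf T$. We denote by $C(s)$ the component of $\bigcap_{\alpha(s)=1}\ker\alpha$ containing $s$. It is the smallest layer containing $s$. The fixed spaces of $s$ and $C(s)$ in $\mathfrak g\oplus V$ agree, so
$$\mathbf G_s=\mathbf G_{C(s)},\qquad\mathbf H_s=\mathbf H_{C(s)}.$$

Similarly let $C$ be a layer and let $y\in\mathfrak h_C$ be semisimple. Choose $\mathbf T\supseteq C$ with $y\in\mathfrak t$. Intersect the kernels of those $\alpha$ with $\alpha(C)=1$ and $d\alpha(y)=0$, and let $C[y]$ be the component containing $C$. It is the smallest layer $C'\supseteq C$ with $y\in\mathfrak z_{C'}$. Its fixed space in $\mathfrak g\oplus V$ is the kernel of $y$ on $\mathfrak g_C\oplus V_C$, so
$$(\mathbf G_C)_y=\mathbf G_{C[y]},\qquad(\mathbf H_C)_y=\mathbf H_{C[y]}.$$
Neither $C(s)$ nor $C[y]$ depends on $\mathbf T$.

**Lemma 4.2.** *Let $C$ be an $F$-stable layer and $s\in C^F$.*

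*(a) If $C=C(s)$, then $\chi_A(s\exp n)=b_C(s,n)$ for all nilpotent $n\in\mathfrak g_C^F$.*

*(b) If $y\in\mathfrak h_C^F$ is semisimple and $C'=C[y]$, then $b_C(s,y+n)=b_{C'}(s,n)$ for all nilpotent $n\in\mathfrak g_{C'}^F$.*

*Proof.* By 3.3 we need only compare the sets of $D$ over which we sum.

In (a), suppose $s\in D$. Then $\mathbf G_D$ is a subgroup of maximal rank in $\mathbf G_s=\mathbf G_C$, so $C\subseteq Z(\mathbf G_C)\subseteq Z(\mathbf G_D)$. As $C$ is connected and meets the component $D$, we get $C\subseteq D$. The converse is clear.

In (b), suppose $D\supseteq C$ and $y\in\mathfrak z_D$. Then $\mathbf G_D\leqslant(\mathbf G_C)_y=\mathbf G_{C'}$, and the same argument gives $C'\subseteq D$. Conversely, $C'\subseteq D$ gives $y\in\mathfrak z_{C'}\subseteq\mathfrak z_D$. ∎

**4.3.** For $h\in H$ put
$$\omega(h)=\frac{|\ker(h-1\mid V^F)|}{|\mathfrak u^F|}\sum_{z\in\mathfrak u^F}\chi_A(h\exp z)\,\psi(-\varphi(z)).$$
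Frobenius reciprocity gives $\langle\chi_A,\Gamma\rangle=|H|^{-1}\sum_h\omega(h)$. For an $F$-stable layer $C$, and for $s\in C^F$ and $y\in\mathfrak h_C^F$, put
$$\omega_C(s,y)=\frac{|\ker(y\mid V_C^F)|}{|\mathfrak u_C^F|}\sum_{z\in\mathfrak u_C^F}b_C(s,y+z)\,\psi(-\varphi(z)).$$

**Lemma 4.4.** *If $s\exp n$ is the Jordan decomposition of an element of $H$, then $\omega(s\exp n)=\omega_{C(s)}(s,n)$. Also $\omega_C(s,y)=\omega_{C[y_s]}(s,y_n)$.*

*Proof.* Put $h=s\exp n$ and $C=C(s)$. The semisimple part of an element of $h\mathbf U$ lies in $s\mathbf U$, so it is $\mathbf U$-conjugate to $s$. The elements whose semisimple part equals $s$ form $h\mathbf U_C$. The centraliser $\mathbf U_C$ of $s$ in $\mathbf U$ is connected. By Lang's theorem, $hU$ is therefore the disjoint union of $|U|/|U_C|$ conjugates of $hU_C$ under $U$.

The summand defining $\omega(h)$ is invariant under this conjugation. So we may replace the average over $\mathfrak u^F$ by the average over $\mathfrak u_C^F$.

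For $z\in\mathfrak u_C$ we have $\exp(n)\exp(z)=\exp(n+z')$. The map $z\mapsto z'$ is a bijection of $\mathfrak u_C^F$, and $z'-z\in[\mathfrak h+\mathfrak u,\mathfrak u]$, so $\varphi(z')=\varphi(z)$. By $(\star_2)$ the fixed space of $h$ in $V$ is the kernel of $n$ on $V_C$. The first assertion now follows from 4.2(a).

For the second put $C'=C[y_s]$. In the same way, $y+\mathfrak u_C^F$ is the disjoint union of $|U_C|/|U_{C'}|$ conjugates of $y+\mathfrak u_{C'}^F$. So we may average over $\mathfrak u_{C'}^F$. For $z\in\mathfrak u_{C'}$, the element $y+z$ has semisimple part $y_s$ and nilpotent part $y_n+z$. Finally $\ker(y\mid V_C)=\ker(y_n\mid V_{C'})$. Apply 4.2(b). ∎

Let $\mu$ be the Möbius function of the set of $F$-stable layers, ordered by inclusion.

**Proposition 4.5.** *We have*
$$|H|\,\langle\chi_A,\Gamma\rangle=\sum_{C\subseteq C'}\mu(C,C')\sum_{s\in C^F}\ \sum_n\omega_{C'}(s,n),$$
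*where $C$ and $C'$ are $F$-stable layers and $n$ runs over the nilpotent elements of $\mathfrak h_{C'}^F$.*

*Proof.* By Jordan decomposition and 4.4, the left side is
$$\sum_{C'}\ \sum_{s:\,C(s)=C'}\ \sum_n\omega_{C'}(s,n).$$
We have $s\in C$ if and only if $C(s)\subseteq C$. By Möbius inversion, the indicator function of the condition $C(s)=C'$ is therefore $\sum_{C\subseteq C'}\mu(C,C')1_C(s)$. ∎

## 5. Passing to the Lie Algebra

**5.1.** Let $C$ be a layer of $\mathbf T$ and put $\mathfrak a=(\mathfrak t/\mathfrak z_C)^*$. We regard $\mathfrak a$ as the space of $\mathbf T$-fixed vectors in $(\mathfrak h_C/\mathfrak z_C)^*$.

We call $\xi\in\mathfrak a$ *generic* if it is non-zero on every coroot of $\mathbf H_C$, and non-zero on $\mathfrak z_{C'}$ for every layer $C'$ with $C\subsetneq C'\subseteq\mathbf T$. The set $\mathfrak a^{\mathrm{gen}}$ of generic elements is the complement of finitely many proper subspaces. A generic element has stabiliser $\mathbf T$ in $\mathbf H_C$. For a conjugate $\eta$ of such an element we denote its stabiliser by $\mathbf T_\eta$.

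Let $N_C$ be the number of positive roots of $\mathbf H_C$. If $C$, $\mathbf T$ and $\xi$ are $F$-stable we put
$$\tau(C,\xi)=\frac{q^{-N_C}}{|H_C|\,|\mathfrak z_C^F|}\sum_{s\in C^F}\ \sum_{y\in\mathfrak h_C^F}\ \sum_{\eta\in H_C\xi}\omega_C(s,y)\,\psi(\eta(y)).$$

**5.2.** We need Springer's hypothesis, proved by Kazhdan [Kaz77] (see also [Le05, Chapter 7]). For $y\in\mathfrak h_C^F$ and $\mathbf J=(\mathbf H_C)_{y_s}$ it reads
$$\sum_{\eta\in H_C\xi}\psi(\eta(y))=\epsilon_{\mathbf H_C}\epsilon_{\mathbf T}\,q^{N_C}\frac{|T|}{|J|}\sum_{\eta\in H_C\xi,\ \mathbf T_\eta\leqslant\mathbf J}\psi(\eta(y_s))\,Q^{\mathbf J}_{\mathbf T_\eta}(y_n),\tag{5.1}$$
where $Q^{\mathbf J}_{\mathbf T_\eta}$ is the Green function of Deligne and Lusztig. The expansion of the trivial character in [DL76, §7.14] gives
$$\sum_{\mathbf T'\leqslant\mathbf J}\frac{|T'|}{|J|}\,Q^{\mathbf J}_{\mathbf T'}=1,\tag{5.2}$$
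where the sum is over the $F$-stable maximal tori.

**Proposition 5.3.** *Assume $q$ is large enough that we can choose an $F$-fixed generic element $\xi_{C,\mathbf T}$ for every $F$-stable pair $C\subseteq\mathbf T$. Then*
$$\langle\chi_A,\Gamma\rangle=\frac1{|H|}\sum_{C\subseteq\mathbf T}|T|\,\epsilon_{\mathbf H_C}\epsilon_{\mathbf T}\,\tau(C,\xi_{C,\mathbf T}).$$

*Proof.* Fix $C$ and $s\in C^F$. In the sum defining $\tau$, write $y=y_s+n$ and $C'=C[y_s]$. Then $n$ is a nilpotent element of $\mathfrak h_{C'}^F$, and $\omega_C(s,y)=\omega_{C'}(s,n)$ by 4.4.

Fix $C'$ and $n$, and insert (5.1), in which $\mathbf J=\mathbf H_{C'}$. The only factor which still depends on $y_s$ is $\psi(\eta(y_s))$.

If $\mathbf T_\eta\leqslant\mathbf J$ then $C'\subseteq\mathbf T_\eta$. Let $C''$ be an $F$-stable layer with $C\subseteq C''\subseteq C'$. By genericity, the sum of $\psi\circ\eta$ over $\mathfrak z_{C''}^F$ is zero unless $C''=C$, in which case it is $|\mathfrak z_C^F|$. Since $y_s\in\mathfrak z_{C''}$ if and only if $C[y_s]\subseteq C''$, Möbius inversion gives
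$$\sum_{y_s:\ C[y_s]=C'}\psi(\eta(y_s))=\mu(C,C')\,|\mathfrak z_C^F|.$$

Each $H_C$-conjugate of $\mathbf T$ occurs as $\mathbf T_\eta$ for exactly $|N_{H_C}(\mathbf T)|/|T|$ elements $\eta$. Now sum over all $\mathbf T\supseteq C$. The coefficient of $\omega_{C'}(s,n)$ in $\sum_{\mathbf T}|T|\,\epsilon_{\mathbf H_C}\epsilon_{\mathbf T}\,\tau(C,\xi_{C,\mathbf T})$ is
$$\mu(C,C')\sum_{\mathbf T}\frac{|T|}{|H_C|}\cdot\frac{|N_{H_C}(\mathbf T)|}{|J|}\sum_{\mathbf T'\leqslant\mathbf J,\ \mathbf T'\sim\mathbf T}Q^{\mathbf J}_{\mathbf T'}(n),$$
where $\sim$ denotes $H_C$-conjugacy. The class of $\mathbf T$ has $|H_C|/|N_{H_C}(\mathbf T)|$ members, so by (5.2) this coefficient equals $\mu(C,C')$. The result follows from 4.5. ∎

## 6. The Multiplicity Varieties

> In this section we fix a layer $C\subseteq\mathbf T$. We drop the subscript $C$ from $\mathbf G$, $\mathbf H$, $\mathbf U$, $\mathbf Z$, their Lie algebras, $V$, $N$, $\mathcal N$ and $\mathscr P$. The slice $\mathcal S$ is that of $\mathbf G_C$.

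**6.1.** The torus $\mathbf Z$ is central in $\mathbf G$ and acts trivially on $V$. Put $\overline{\mathbf H}=\mathbf H/\mathbf Z$ and $\overline{\mathbf G}=\mathbf G/\mathbf Z$. Define the moment map $\nu:V\times V^*\to\mathfrak h^*$ by $\nu(v,v^*)(y)=v^*(yv)$.

For generic $\xi$ let $X_\xi$ be the affine scheme of all
$$(\eta,x,v,v^*)\in\mathbf H\xi\times(\mathcal S\cap\mathcal N)\times V\times V^*$$
satisfying
$$\eta+x|_{\mathfrak h}+\nu(v,v^*)=0.\tag{6.1}$$
All three terms vanish on $\mathfrak z$, so this is an equation in $(\mathfrak h/\mathfrak z)^*$. We put $\mathcal X_\xi=[X_\xi/\overline{\mathbf H}]$ and
$$\mathscr F=x^*\mathscr P[2d](d),\qquad d=N+\dim V-\dim\mathbf U-\dim\overline{\mathbf H}.$$
This makes sense because the connected group $\mathbf Z$ acts trivially on $\mathcal N$, so that $\mathscr P$ is $\overline{\mathbf G}$-equivariant.

**Lemma 6.2.** *If $C$, $\mathbf T$ and $\xi$ are $F$-stable, then $\tau(C,\xi)=\sum_i(-1)^i\operatorname{Tr}(F,H^i_c(\mathcal X_\xi,\mathscr F))$.*

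*Proof.* We have $|\ker(y\mid V^F)|=q^{-\dim V}\sum_{v,v^*}\psi(\nu(v,v^*)(y))$. Insert (3.2) into the definition of $\omega_C$. The average over $z$ restricts $x$ to $\varphi+\mathfrak u^\perp$. Using (2.1) and the $\mathbf U$-invariance of $x|_{\mathfrak h}$, we obtain
$$\sum_{s\in C^F}\omega_C(s,y)=|Z|\,q^{\dim\mathbf U-\dim V}\sum_{x\in(\mathcal S\cap\mathcal N)^F}\ \sum_{v,v^*}\chi_{\mathscr P}(x)\,\psi\bigl(x(y)+\nu(v,v^*)(y)\bigr).$$
Multiply by $\psi(\eta(y))$ and sum over $y$. This imposes (6.1) and contributes a factor $|\mathfrak h^F|$. Therefore
$$\tau(C,\xi)=\frac{q^{-d}}{|\overline{\mathbf H}^F|}\sum_{X_\xi^F}\chi_{\mathscr P}(x),$$
and the trace formula gives the result. ∎

**6.3.** We now extend the $X_\xi$ to a family over the whole of $\mathfrak a$. Fix a Borel subgroup $\mathbf B\supseteq\mathbf T$ of $\mathbf H$.

Consider the pairs $(\mathbf B',\eta)$, where $\mathbf B'$ is a Borel subgroup of $\mathbf H$ and $\eta\in(\mathfrak h/\mathfrak z)^*$ vanishes on the nilradical of $\mathfrak b'$. Conjugating $\mathbf B'$ to $\mathbf B$ and restricting $\eta$ to $\mathfrak t$ defines a smooth map $f$ from this variety to $\mathfrak a$. Over $\mathfrak a^{\mathrm{gen}}$, forgetting $\mathbf B'$ identifies it with the family of orbits $\mathbf H\xi$.

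Let $X$ be the scheme of all $(\mathbf B',\eta,x,v,v^*)$ with $x\in\mathcal S\cap\mathcal N$ which satisfy (6.1). The fibre of $f:X\to\mathfrak a$ at a generic $\xi$ is $X_\xi$. Let $\mathbb G_m$ act by
$$t\cdot(\mathbf B',\eta,x,v,v^*)=(\mathbf B',\,t^2\eta,\,t^2\gamma(t)x,\,tv,\,tv^*).$$
This action commutes with $\overline{\mathbf H}$ and multiplies $f$ by $t^2$.

The scheme $X$ is closed in $(\mathbf H/\mathbf B)\times E$, where
$$E=\mathfrak a\times\mathfrak h^*\times\mathcal S\times V\times V^*.$$
Taking $\varphi$ as the origin of $\mathcal S$, the space $E$ is an $\overline{\mathbf H}$-module on which $\mathbb G_m$ acts with positive weights. So $R=\mathbb K[E]^{\overline{\mathbf H}}$ is non-negatively graded, with $R_0=\mathbb K$.

Choose a character $\theta$ of $\mathbf T/\mathbf Z$ which defines an ample line bundle on $\mathbf H/\mathbf B$ and is non-trivial on $\mathbf Z_{C'}$ for every layer $C'$ with $C\subsetneq C'\subseteq\mathbf T$. Let $X^{\mathrm{ss}}\subseteq X$ be the semistable locus for this line bundle.

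**Lemma 6.4.** *Every point of $X^{\mathrm{ss}}$ has finite stabiliser in $\overline{\mathbf H}$, and its infinitesimal stabiliser in $\mathfrak h$ is $\mathfrak z$. Every point of $X$ lying over $\mathfrak a^{\mathrm{gen}}$ is semistable.*

*Proof.* Call a point of $X$ *degenerate* if it is fixed by $\mathbf Z_{C'}$ for some layer $C'$ with $C\subsetneq C'\subseteq\mathbf B'$. After conjugating, we may then assume that $\mathbf B'=\mathbf B$ and $C'\subseteq\mathbf T$.

A degenerate point is not semistable, because $\mathbf Z_{C'}$ acts non-trivially on the fibre of the line bundle. Nor does it lie over $\mathfrak a^{\mathrm{gen}}$. Indeed, $x$ is nilpotent and fixed by $\mathbf Z_{C'}$, so it vanishes on $\mathfrak z_{C'}$. So does $\nu(v,v^*)$, and hence so does $\eta$ by (6.1).

A point fixed by a torus $\mathbf Z'\supsetneq\mathbf Z$ is degenerate. To see this, choose a maximal torus of $\mathbf B'$ containing $\mathbf Z'$. Intersect the kernels of those $\alpha\in\Psi$ which are trivial on both $C$ and $\mathbf Z'$, and let $C'$ be the component containing $C$. Then $\mathbf Z_{C'}$ contains $\mathbf Z'$ and has the same fixed vectors in $E$. In the same way, a point fixed infinitesimally by a semisimple $a\in\mathfrak h\setminus\mathfrak z$ is degenerate, with $C'=C[a]$.

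A closed orbit in $X^{\mathrm{ss}}$ is affine, so its stabiliser in $\overline{\mathbf H}$ has reductive identity component. This contains no non-trivial torus, so the stabiliser is finite. Every orbit closure in $X^{\mathrm{ss}}$ contains a closed orbit. Hence all stabilisers in $X^{\mathrm{ss}}$ are finite.

An infinitesimal stabiliser is closed under Jordan decomposition. At a semistable point its semisimple elements lie in $\mathfrak z$. It contains no non-zero nilpotent element $a$, since otherwise every $\exp(ta)$ would fix the point, by $(\star_2)$. So it equals $\mathfrak z$.

Finally, suppose that a point over a generic $\xi$ is unstable. Apply the Hilbert–Mumford–Kempf theorem [Ke78, Theorem 1.4] to the product of $E$ with the affine cone over $\mathbf H/\mathbf B$. It gives a non-trivial cocharacter of $\overline{\mathbf H}$ along which the point has a limit in $X$. This limit is degenerate and lies over $\xi$, a contradiction. ∎

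It follows that $\mathcal X=[X^{\mathrm{ss}}/\overline{\mathbf H}]$ is a separated Deligne–Mumford stack, and that it is proper over $\operatorname{Spec}R$. Its fibres over $\mathfrak a^{\mathrm{gen}}$ are the $\mathcal X_\xi$. We define $\mathscr F$ on $\mathcal X$ by the formula in 6.1.

**Lemma 6.5.** *The morphism $(x,f):\mathcal X\to[\mathcal N/\overline{\mathbf G}]\times\mathfrak a$ is smooth.*

*Proof.* By (2.1), we may identify $\mathbf U\times X^{\mathrm{ss}}$ with an open subset $X^+$ of the scheme defined like $X$ but with $\varphi+\mathfrak u^\perp$ in place of $\mathcal S$. It suffices to show that the map
$$\mathbf G\times X^+\longrightarrow\mathcal N\times\mathfrak a,\qquad(g,\mathbf B',\eta,x,v,v^*)\longmapsto(g^{-1}x,\,f(\mathbf B',\eta))$$
is smooth.

Use $x'=g^{-1}x$ as a coordinate. The scheme of all $(g,x',\mathbf B',\eta,v,v^*)$, with no equations imposed, is smooth over $\mathcal N\times\mathfrak a$. Inside it, $\mathbf G\times X^+$ is open in the zero scheme of the map
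$$\bigl(\eta+(gx')|_{\mathfrak h}+\nu(v,v^*),\ (gx'-\varphi)|_{\mathfrak u}\bigr)\in(\mathfrak h/\mathfrak z)^*\oplus\mathfrak u^*.$$
By the Jacobian criterion it is enough to show that the differential of this map, relative to $\mathcal N\times\mathfrak a$, is surjective. By $\mathbf U$-equivariance we may assume that $x\in\mathcal S$.

Suppose that $a+z\in\mathfrak h\oplus\mathfrak u$ annihilates the image of the differential. Varying $g$ gives $(a+z)x=0$. Varying $(v,v^*)$ gives $av=0$ and $av^*=0$. Varying $(\mathbf B',\eta)$ within a fibre of $f$ gives $a\eta=0$ and $a\in\mathfrak b'$.

The vector $ax$ is tangent to $\mathcal S$, so (2.1) forces $z=0$ and $ax=0$. Thus $a$ lies in the infinitesimal stabiliser of the point, and $a\in\mathfrak z$ by 6.4. ∎

**Proposition 6.6.** *Each sheaf $R^if_!\mathscr F$ on $\mathfrak a$ is geometrically constant and pure of weight $i$. It is zero for $i<0$.*

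*Proof.* We may enlarge $\mathbb F_q$ so that all our choices are defined over it. Every equivariant local system on a nilpotent orbit is also equivariant for multiplication by $t^2$, as one sees from the cocharacter of an $\mathfrak{sl}_2$-triple. So $\mathscr F$ is $\mathbb G_m$-equivariant.

*Constancy.* Consider the stack
$$\{(a,t,\xi)\in\mathcal X\times\mathbb A^1\times\mathfrak a\mid f(a)=t^2\xi\}.$$
Remove from it the points where $t=0$ and $a$ maps to the vertex of $\operatorname{Spec}R$, and call the result $\mathcal X'$. Let $\mathbb G_m$ act on $a$ as in 6.3, on $t$ with weight $1$, and trivially on $\xi$.

The quotient $\overline{\mathcal X}=[\mathcal X'/\mathbb G_m]$ has finite stabilisers. It is proper over $\operatorname{Proj}(R[t])\times\mathfrak a$, and hence over $\mathfrak a$. The open substack $t\neq0$ is $\mathcal X$. Let $j$ be its inclusion.

By 6.5 and base change, the map $\mathcal X'\to[\mathcal N/\overline{\mathbf G}]\times\mathbb A^1\times\mathfrak a$ is smooth. The inverse image of $j_!\mathscr F$ on $\mathcal X'$ is, up to shift and twist, the inverse image of an external product. Its three factors are $\mathscr P$, the extension by zero of $\overline{\mathbb Q}_\ell$ from $\mathbb G_m$ to $\mathbb A^1$, and the constant sheaf on $\mathfrak a$. Thus $j_!\mathscr F$ is universally locally acyclic over $\mathfrak a$. By properness, each $R^if_!\mathscr F$ is a local system.

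This local system is $\mathbb G_m$-equivariant. So its inverse images under $(t,\xi)\mapsto t^2\xi$ and $(t,\xi)\mapsto\xi$ are isomorphic on $\mathbb G_m\times\mathfrak a$, and hence on $\mathbb A^1\times\mathfrak a$. Setting $t=0$ shows that it is constant.

*Purity.* It now suffices to consider the fibre $\mathcal X_0=f^{-1}(0)$. By 6.5, the restriction of $\mathscr F$ to $\mathcal X_0$ is pure of weight $0$. So its direct image $K$ under the proper map $\mathcal X_0\to\operatorname{Spec}R$ is also pure of weight $0$.

The complex $R\Gamma_c(\operatorname{Spec}R,K)$ has weights $\leqslant0$. By the contraction principle it equals $i^!K$, where $i$ is the inclusion of the vertex, so it also has weights $\geqslant0$.

*Vanishing.* Here we use a generic fibre. By 6.5 and a dimension count, $X_\xi$ is smooth over $[\mathcal N/\overline{\mathbf G}]$, and if it is non-empty then
$$\dim X_\xi-\dim\mathcal N=2d+\dim\overline{\mathbf H}.$$
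So $\mathscr F$ is perverse on $\mathcal X_\xi$. This stack has finite stabilisers and an affine coarse moduli space. Artin's vanishing theorem therefore gives $H^i_c(\mathcal X_\xi,\mathscr F)=0$ for $i<0$. ∎

**6.7.** We define
$$\mathcal V^i_{C,\mathbf T}=H^0(\mathfrak a^{\mathrm{gen}},R^if_!\mathscr F).$$
By 6.6, it maps isomorphically onto $H^i_c(\mathcal X_\xi,\mathscr F)$ for every generic $\xi$. Over $\mathfrak a^{\mathrm{gen}}$ the family is the one described in 6.1, which involves neither $\mathbf B$ nor $\theta$. So $\mathcal V_{C,\mathbf T}$ depends canonically on the pair $(C,\mathbf T)$.

## 7. Proof of the Main Theorem

> We return to the notation in force before Section 6.

**7.1.** Fix an $F$-stable maximal torus $\mathbf T_0\leqslant\mathbf H$, with Weyl group $W$. For a layer $C\subseteq\mathbf T_0$ let $\varepsilon_C$ be the line of functions $\phi$ on the set of positive systems of $\mathbf H_C$ which satisfy $\phi(wP)=\det(w)\phi(P)$ for all $w$ in the Weyl group of $\mathbf H_C$.

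The local system $\mathscr G$ is equivariant and our constructions are canonical. So the normaliser of $\mathbf T_0$ in $\mathbf H$ acts on
$$\mathcal V^i=\bigoplus_{C\subseteq\mathbf T_0}\mathcal V^i_{C,\mathbf T_0}\otimes\varepsilon_C,$$
permuting the summands, and this action is compatible with $F$. The connected group $\mathbf T_0$ acts trivially, so we obtain an action of $W$. We set
$$\mathcal M^i=(\mathcal V^i)^W.\tag{7.1}$$
By 6.6, this space is pure of weight $i$ and is zero for $i<0$.

**7.2.** *Proof of Theorem 1.4(a).* Assume first that $q$ is as in 5.3. For an $F$-stable pair $C\subseteq\mathbf T$, Lemma 6.2 and 6.7 give
$$\tau(C,\xi)=\sum_i(-1)^i\operatorname{Tr}(F,\mathcal V^i_{C,\mathbf T}).$$
The trace of $F$ on the line attached to $(C,\mathbf T)$ as in 7.1 is $\epsilon_{\mathbf H_C}\epsilon_{\mathbf T}$.

If $\Phi$ is an $H$-invariant function on the $F$-stable maximal tori, then
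$$\frac1{|H|}\sum_{\mathbf T}|T|\,\Phi(\mathbf T)=\frac1{|W|}\sum_{w\in W}\Phi(\mathbf T_w),$$
where $\mathbf T_w$ is of type $w$. Conjugation in $\mathbf H$ identifies $(\mathbf T_w,F)$ with $(\mathbf T_0,\dot wF)$. Only the $\dot wF$-stable layers contribute to the trace of $\dot wF$ on $\mathcal V^i$. So 5.3 becomes
$$\langle\chi_A,\Gamma\rangle=\sum_i(-1)^i\frac1{|W|}\sum_{w\in W}\operatorname{Tr}(\dot wF,\mathcal V^i)=\sum_i(-1)^i\operatorname{Tr}(F,\mathcal M^i).$$

For arbitrary $q$ this proves the formula for all large $m$, since $\mathcal M$ is unchanged when $F$ is replaced by $F^m$. Multiply both sides by $|(\mathbf H\mathbf U)^{F^m}|$. By the trace formula, each side is then a finite linear combination of functions $m\mapsto\alpha^m$ with $\alpha\neq0$. Two such functions which agree for large $m$ agree for all $m\geqslant1$. ∎

**7.3.** *Proof of Theorem 1.4(b).* Now $\mathbf U=1$. We express the Möbius function in 4.5 as an alternating count of chains:
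$$|H|\,\langle\chi_A,\Gamma\rangle=\sum_{l\geqslant0}(-1)^l\sum_{C_0\subsetneq\dots\subsetneq C_l}\ \sum_n\ |\ker(n\mid V_{C_l}^F)|\sum_{s\in C_0^F}b_{C_l}(s,n).$$
Here the layers are $F$-stable and $n\in\mathfrak h_{C_l}^F$ is nilpotent.

Over $\mathbb K$, the tuples $(C_0,\dots,C_l,n)$ form finitely many $\mathbf H$-orbits. On an $F$-stable orbit $\mathbf H/\mathbf J$ the summand is the trace function of an equivariant Weil complex, with stalk
$$R\Gamma_c(\ker(n\mid V_{C_l}))\otimes R\Gamma_c(C_0\times\{n\},\mathscr B_{C_l}).$$
The cohomology sheaves of $\mathscr B_{C_l}$ on $C_0\times\{n\}$ are sums of Kummer local systems. By 3.3(d), the eigenvalues of Frobenius on this stalk therefore lie in $q^{c/2}\Lambda$.

An equivariant local system on $\mathbf H/\mathbf J$ becomes constant on $\mathbf H/\mathbf J^\circ$. The eigenvalues on $H^*_c(\mathbf H/\mathbf J^\circ)$ lie in $\Lambda$, because this is true of the cohomology of $\mathbf H$ and of the classifying stack of $\mathbf J^\circ$. We conclude that
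$$|\mathbf H^{F^m}|\,\langle\chi_A,\Gamma\rangle_m=\sum_ja_j\alpha_j^m\qquad\text{with }a_j\in\mathbb Z\text{ and }\alpha_j\in q^{c/2}\Lambda.\tag{7.2}$$

Choose $k$ such that $F^k$ is split on $\mathbf H$. Then $|\mathbf H^{F^{km}}|=D(q^{km})$ for a non-zero polynomial $D$. In the group ring of $\overline{\mathbb Q}_\ell^\times$ consider
$$\sigma=\sum_i(-1)^i\sum_\alpha[\alpha^k],$$
where $\alpha$ runs over the eigenvalues of $F$ on $\mathcal M^i$, with multiplicity. Let $\Lambda_k$ be the group of $k$th powers of elements of $\Lambda$.

By (a), (7.2) and the linear independence of characters, $D([q^k])\sigma$ is supported on the coset $q^{kc/2}\Lambda_k$. Multiplication by $D([q^k])$ is injective and respects the decomposition into $\Lambda_k$-cosets. So $\sigma$ is supported on the same coset.

By purity there is no cancellation in $\sigma$. Hence every eigenvalue of $F$ on $\mathcal M$ lies in $q^{c/2}\Lambda$. An eigenvalue on $\mathcal M^i$ has weight $i$, so $i\equiv c\pmod2$ and the eigenvalue is $q^{i/2}$ times a root of unity. The last formula in (b) holds whenever $m$ is divisible by the orders of these roots of unity. ∎

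**Remark 7.4.** Suppose that $\mathbf H=1$ and $V=0$. There is a single layer, and $\mathcal M$ is, up to shift and twist, the costalk of $\mathscr P_{\{1\}}$ at $\varphi$. This is Lusztig's description of the multiplicities in a GGGR.

For another example let $\mathbf H$ be a maximal torus of $\mathrm{PGL}_2$, let $V=0$, and let $\chi_A$ be the Steinberg character. The layers are $\mathbf H$ and $\{1\}$, and each contributes a line in degree $0$. If $\mathbf H$ is split, the multiplicity is $1+1$. If it is non-split, $F$ acts by $-1$ on the first line, and the multiplicity over $\mathbb F_{q^m}$ is $1+(-1)^m$.

## 8. Orbits, Almost Characters and Special Characters

**8.1.** *Proof of Corollaries 1.5 and 1.6.* For 1.5, apply Theorem 1.4(b) to the diagonal $\mathbf G\leqslant\mathbf G^r$, with $V=0$ and $A=A_1\boxtimes\dots\boxtimes A_r$.

For 1.6 we may assume that $r\geqslant1$, by adding a factor with $\mathbf P_j=\mathbf H$. The permutation character on $(\mathbf H/\mathbf P_j)^{F^m}$ is the trace function of the complex induced from the constant sheaf on a Levi subgroup. This complex is a sum of shifts $A[-\dim\mathbf H]$ of character sheaves with full support. So, for sufficiently divisible $m$, the permutation character is a fixed sum of functions $\chi_A$ with $c=0$.

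The number of orbits is the multiplicity of the trivial character in the permutation character. It is therefore a fixed sum of multiplicities covered by Theorem 1.4(b), for $\mathbf H\leqslant\mathbf H^r$ and the module $V$, each with $c=0$. ∎

**8.2.** Suppose that $\mathbf G$ is split, with Weyl group $W$. For $E\in\operatorname{Irr}(W)$ consider the almost character
$$R_E=\frac1{|W|}\sum_{w\in W}\operatorname{Tr}(w,E)\,R_{\mathbf T_w}^{\mathbf G}(1).$$
It is the function $\chi_A$ attached to the $E$-component of the Grothendieck–Springer sheaf (see [Sh95]). In type $\mathsf A$ the $R_E$ are the unipotent characters. The next result shows that the Kronecker coefficients of $W$ are lower bounds for their tensor product multiplicities, in every type.

**Corollary 8.3.** *Let $E_1,\dots,E_r\in\operatorname{Irr}(W)$. For sufficiently divisible $m$ we have $\langle R_{E_1}\cdots R_{E_r},1\rangle_m=P(q^m)$, where $P$ has coefficients in $\mathbb N_0$ and*
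$$P(0)\geqslant\dim(E_1\otimes\dots\otimes E_r)^W.$$

*Proof.* Here $c=0$, so the first assertion follows from 1.4(b). For the layer $C=\mathbf T_0$, the stack $\mathcal X$ is a point and $W$ acts trivially on $\varepsilon_C$. Moreover $\mathcal V_{C,\mathbf T_0}=E_1\otimes\dots\otimes E_r$, placed in degree $0$. Its $W$-invariants form a summand of $\mathcal M^0$. ∎

**8.4.** We end with the second step of the plan in 1.1. If $Z(\mathbf G)$ is connected, then the $\chi_A$ are almost characters up to scalars [Sh95]. So the multiplicities of the irreducible characters are obtained from those in Theorem 1.4 by applying the scalars and Lusztig's Fourier matrices [Lu84b, Theorem 4.23].

Let $\mathbf G$ be a product of split adjoint groups of classical type. A family of unipotent characters $\{\rho_x\}$ is indexed by a symplectic $\mathbb F_2$-space of some order $4^k$, with $\rho_0$ the special character. The corresponding character sheaves $A_y$ have supports of even codimension. Shoji's determination of the scalars [Sh97] gives, for sufficiently divisible $m$,
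$$\rho_x=2^{-k}\sum_y(-1)^{\langle x,y\rangle}\chi_{A_y}.\tag{8.1}$$

**Corollary 8.5.** *Let $e=0$, and consider a family satisfying (8.1) whose character sheaves have supports of even codimension. For sufficiently divisible $m$ we have $2^k\langle\rho_x,\Gamma\rangle_m=P_x(q^m)$, where the $P_x$ are polynomials with integer coefficients. The coefficients of $P_0$ and of each $P_0\pm P_x$ are non-negative. In particular, if some member of the family occurs in $\Gamma$ then the special character occurs, and its multiplicity is maximal in the family.*

*Proof.* By 1.4(b) we have $\langle\chi_{A_y},\Gamma\rangle_m=P'_y(q^m)$, where $P'_y$ has coefficients in $\mathbb N_0$. By (8.1), $P_x=\sum_y(-1)^{\langle x,y\rangle}P'_y$, and in particular $P_0=\sum_yP'_y$. ∎

Taking $\mathbf H$ diagonal, we see that tensor products of special unipotent characters of split classical groups have multiplicities with non-negative coefficients, for sufficiently divisible $m$. These bound the multiplicities for all other members of the same families.
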